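\documentclass[a4paper,12pt]{article}

\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\A}{\mathbb A}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\q}{\mathfrak q}
\newcommand{\kb}{\overline{k}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dk}{\operatorname{DK}}
\newcommand{\ml}{\operatorname{ML}}

\title{On the threefolds $a(x)y=F(x,z,t)$ and polynomials with plane generic fibre in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

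\begin{document}
\maketitle

\begin{abstract}
Let $k$ be any field. We prove that a polynomial in three variables over $k$ whose generic fibre is an affine plane is a coordinate. This extends a theorem of Kaliman to positive characteristic. It follows that $G=a(X)Y-F(X,Z,T)$ defines an affine three-space if and only if $G$ is a coordinate, if and only if $F(\lambda,Z,T)$ is a coordinate over $k(\lambda)$ for each root $\lambda$ of $a$. Ghosh, Gupta and Pal obtained this criterion when the characteristic is zero or $a$ has no simple root; we need neither assumption. The proof combines exponential maps with the $\ell$-adic cohomology of truncated loop spaces.
\end{abstract}

\section{Introduction}

In this paper $k$ is a field, of any characteristic unless we say otherwise, and $\kb$ is an algebraic closure of $k$. Rings are commutative and $X,Y,Z,T,U$ are indeterminates. The notation $B=R^{[n]}$ means that $B$ is a polynomial algebra in $n$ variables over $R$. An element $g$ of such an algebra is a \emph{coordinate} if $B=R[g]^{[n-1]}$.

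The Russell cubic, and the threefolds of Asanuma with which Gupta disproved the cancellation property of $\A^3$ in positive characteristic (\cite{As}, \cite{G1}), belong to the following family of domains:
\begin{equation}\label{AI}
G:=a(X)Y-F(X,Z,T),\qquad A:=\frac{k[X,Y,Z,T]}{(G)},\qquad \deg a\geqslant 1 .
\end{equation}
Write $x$ for the image of $X$ in $A$. Ghosh, Gupta and Pal study the following problem in \cite{GGP}.

\medskip\noindent
{\bf Question 1.} For which $a$ and $F$ is $A=k^{[3]}$? When this happens, is $G$ a coordinate, and can $X$ be included in the same system of coordinates?

\medskip
In characteristic zero the question was answered in \cite{KVZ}, \cite{Mau} and \cite{EEO}. In arbitrary characteristic, Gupta settled the case $a=X^d$, $d\geqslant2$ (\cite{G2}). The paper \cite{GGP2} treats polynomials $a$ with a multiple root separable over $k$, provided $F$ is congruent to an element of $k[Z,T]$ modulo the radical of $(a)$. The main result of \cite{GGP} is the following.

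\medskip\noindent
{\bf Theorem I.} If $k$ has characteristic zero, or if $a$ has no simple root in $\kb$, then statements (i)--(v) of Theorem~A below are equivalent.

\medskip
We remove both hypotheses, and so answer Question~1 completely (Theorem~\ref{thmA}).

\medskip\noindent
{\bf Theorem A.} Let $k$ be any field and let $G$ and $A$ be as in \eqref{AI}. The following are equivalent:
\begin{enumerate}[\rm(i)]
\item $k[X,Y,Z,T]=k[X,G]^{[2]}$.
\item $k[X,Y,Z,T]=k[G]^{[3]}$.
\item $A=k[x]^{[2]}$.
\item $A=k^{[3]}$.
\item $F(\lambda,Z,T)$ is a coordinate of $k(\lambda)[Z,T]$ for each root $\lambda\in\kb$ of $a$.
\end{enumerate}

The ring $A$ in \eqref{AI} becomes a polynomial ring in two variables over $k(x)$. Thus the implication (iv)$\Rightarrow$(iii) is a special case of a question in which no equation is given.

\medskip\noindent
{\bf Question 2.} Let $A=k^{[3]}$ and let $x\in A\setminus k$ satisfy $A\otimes_{k[x]}k(x)=k(x)^{[2]}$. Is $x$ a coordinate of $A$?

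\medskip
Kaliman proved that the answer is yes over $\bC$ (\cite{Ka}), and Daigle and Kaliman extended this to characteristic zero (\cite{DK}). In characteristic zero one has the Abhyankar--Moh--Suzuki theorem, and Sathaye's theorem that $\A^2$-fibrations over $k[x]$ are trivial (\cite{Sa}). Both fail in positive characteristic. Our main result is that the answer is nevertheless the same (Theorem~\ref{thmB}).

\medskip\noindent
{\bf Theorem B.} Let $k$ be any field, $A=k^{[3]}$ and $x\in A\setminus k$. If $A\otimes_{k[x]}k(x)=k(x)^{[2]}$, then $A=k[x]^{[2]}$.

\medskip
Hence \emph{every} non-trivial $\A^2$-fibration over the affine line is a counterexample to the Zariski Cancellation Problem (Corollary~\ref{zcp}). Theorem~B also extends Maubach's theorem on commuting $\mathbb G_a$-actions on $\A^3$ to all fields (Corollary~\ref{comm}). It shows further that a polynomial in three variables which becomes a coordinate after adjoining one variable is already a coordinate (Corollary~\ref{stable}). In positive characteristic the generic fibre in Theorem~B cannot be replaced by the closed fibres, and the analogue for $\A^2$-fibrations $\A^4\to\A^2$ is false (Example~\ref{sharp}).

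The proof of Theorem~B has two parts. The first reduces a counterexample to a threefold \eqref{AI} in which $a$ has only simple roots. Here the plan of comparing $A$ with a subring $k[x,z,t]$ comes from Sathaye and Kaliman. The passage to a graded ring comes from \cite{ML}, \cite{DHM} and \cite{G2}. What has to be supplied is a description of the graded ring that is valid in all characteristics (Proposition~\ref{global}).

The second part deals with simple roots, where the Makar-Limanov and Derksen invariants are not enough (Example~\ref{mlex}). We use the cohomology of bounded sets of $k((\tau))$-points instead. The idea is modelled on the use of symplectic cohomology to detect exotic affine varieties (\cite{SS}), and on the relation between Floer theory and contact loci proposed in \cite{BBLN}. Over $\bC$, Budur has defined a loop space invariant which vanishes for affine spaces (\cite[\S21]{Bu}). Lemma~\ref{vanish} is a statement of that kind, but we use no result from these three papers.

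Section~\ref{pre} collects the results that we quote. Sections~\ref{prop} and~\ref{loops} contain the two parts of the argument. In Section~\ref{main} we prove Theorems~A and~B and give the corollaries and examples.

\section{Preliminaries}\label{pre}

{\bf Definition.} An \emph{exponential map} on a $k$-domain $B$ is a $k$-algebra homomorphism $\phi=\phi_U:B\to B[U]$, $\phi(b)=\sum_i\phi_i(b)U^i$, with $\phi_0=\mathrm{id}$ and $\phi_V\phi_U=\phi_{U+V}$. Its ring of invariants is $B^\phi=\{b:\phi(b)=b\}$, and $\phi$ is \emph{non-trivial} if $B^\phi\ne B$. As $\phi$ runs over the non-trivial exponential maps, the rings $B^\phi$ generate the Derksen invariant $\dk(B)$, and their intersection is the Makar-Limanov invariant $\ml(B)$.

\medskip
The next facts are standard (see \cite{Cr} for the first two).

\begin{lem}\label{exp}
Let $\phi$ be a non-trivial exponential map on a $k$-domain $B$.
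\begin{enumerate}[\rm(i)]
\item $B^\phi$ is factorially closed in $B$. It contains the leading coefficient of $\phi(b)$ for every $b\neq0$.
\item If $\phi(s)$ has the least possible positive degree and has leading coefficient $b$, then $B[1/b]=B^\phi[1/b][s]=B^\phi[1/b]^{[1]}$.
\item $\phi$ extends to the localization of $B$ at an invariant element, and to the normalization of $B$.
\end{enumerate}
\end{lem}

We need the following result of Gupta (\cite[Proposition~3.7]{G2}; see also \cite[Proposition~2.2]{GGP}).

\begin{prop}\label{gupta}
Let $k$ be algebraically closed, $j\geqslant2$, $0\ne f\in k[Z,T]$ and $B=k[X,Y,Z,T]/(X^jY-f)$. If $\dk(B)=B$, then $f=a_0(Z_1)+a_1(Z_1)T_1$ for some coordinates $Z_1,T_1$ of $k[Z,T]$ and some $a_0,a_1\in k^{[1]}$.
\end{prop}

The three statements below are due to Abhyankar--Moh and Suzuki (\cite{AM}, \cite{Suz}), to Abhyankar--Eakin--Heinzer (\cite[Theorem~4.1]{AEH}), and to Russell--Sathaye (\cite[Theorem~2.3.1]{RS}, in the form of \cite[Theorem~2.6]{BD}).

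\begin{thm}\label{classical}
\begin{enumerate}[\rm(i)]
\item In characteristic zero, $k[Z,T]/(f)=k^{[1]}$ implies that $f$ is a coordinate.
\item If $R\subseteq B\subseteq R^{[n]}$, where $R$ and $B$ are UFDs and $B$ has transcendence degree one over $R$, then $B=R^{[1]}$.
\item Let $R\subseteq B$ be domains, with $B$ finitely generated over $R$. Let $a\in R$ be a product of primes of $R$. Suppose that $B[1/a]=R[1/a]^{[1]}$, and that for each of these primes $\pi$ the map $R/\pi R\to B/\pi B$ is injective and $B/\pi B=(R/\pi R)^{[1]}$. Then $B=R^{[1]}$.
\end{enumerate}
\end{thm}

We record two consequences of the Jung--van der Kulk theorem (\cite{vdK}).

\begin{lem}\label{jvdk}
\begin{enumerate}[\rm(i)]
\item Let $\pi_1,\dots,\pi_s$ be distinct primes of $k[X]$ and let $g_i$ be a coordinate of $(k[X]/\pi_i)[Z,T]$. Then $k[X,Z,T]=k[X,Z_1,T_1]$ for some $Z_1,T_1$ with $Z_1\equiv g_i \pmod{\pi_i}$ for all $i$.
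\item Let $f\in k[Z,T]$ be a coordinate of $\kb[Z,T]$ and let $L$ be the separable closure of $k$. If $L[Z,T]/(f)=L^{[1]}$, then $f$ is a coordinate of $k[Z,T]$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Complete $g_i$ to an automorphism of Jacobian one. This is a product of elementary maps $(Z+h(T),T)$ and $(Z,T+h(Z))$. Lift each $h$ so that it vanishes modulo the other primes, and compose all the lifts.

(ii) Separable forms of the affine line are trivial, so $k[Z,T]/(f)=k[\theta]$. If the images of $Z$ and $T$ are both non-constant, their degrees in $\theta$ are $\deg_Tf$ and $\deg_Zf$. One of these divides the other, since $f$ is a coordinate over $\kb$. An elementary map over $k$ therefore lowers one of them. Eventually one image is constant, and then $f$ has degree one.
\end{proof}

For the rest of this section $k$ is algebraically closed. Cohomology is \'etale cohomology with coefficients in $\overline{\mathbb Q}_\ell$, where $\ell$ is invertible in $k$, and Tate twists are ignored. In characteristic $p>0$ we fix a non-trivial character of $\mathbb F_p$, with Artin--Schreier sheaf $\mathcal L$ on $\A^1$. For a regular function $\varphi$ on a variety $W$ we put $H^*_c(W,\varphi)=H^*_c(W,\varphi^*\mathcal L)$; thus $H^*_c(W,0)=H_c^*(W)$. We use the following properties (\cite{De}).

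\begin{enumerate}
\item[(C1)] A closed subset and its open complement give a long exact sequence. Extension by zero from open subsets commutes with restriction to closed subsets.
\item[(C2)] If $W$ is irreducible of dimension $d$ and $\Omega$ is a non-empty open subset, then $H^{2d}_c(\Omega)\to H^{2d}_c(W)$ is an isomorphism of one-dimensional spaces. For a vector bundle over an affine space, $H_c^*$ is concentrated in the top degree.
\item[(C3)] Let $\varphi=\varphi_0+\sum_{i=1}^d b_iy_i$ on $W\times\A^d$, with $\varphi_0$ and the $b_i$ regular on $W$. Then
\[H^*_c(W\times\A^d,\varphi)\cong H_c^{*-2d}(\{b_1=\dots=b_d=0\},\varphi_0),\]
compatibly with restriction to closed subsets of $W$. We call this \emph{integrating over $y$}.
\end{enumerate}

\begin{lem}\label{curve}
Let $S$ be an integral surface whose normalization admits a dominant morphism to a smooth connected curve $\Gamma$. Then $\dim H^1(\Gamma)\leqslant\dim H^3_c(S)$.
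\end{lem}

\begin{proof}
Let $\nu:\widetilde S\to S$ be the normalization and let $S'$ be the smooth locus of $\widetilde S$. The cokernel of $\overline{\mathbb Q}_\ell\to\nu_*\overline{\mathbb Q}_\ell$ has support of dimension at most one, so $H^3_c(S)\to H^3_c(\widetilde S)$ is onto. As $\widetilde S\setminus S'$ is finite, $H^3_c(\widetilde S)=H^3_c(S')$, and this is dual to $H^1(S')$. Finally $H^1(\Gamma)\to H^1(S')$ is injective, because the image of $\pi_1(S')$ has finite index in $\pi_1(\Gamma)$.
\end{proof}

\section{Some properties of a polynomial with plane generic fibre}\label{prop}

In this section $A=k^{[3]}$, and $x\in A\setminus k$ satisfies $A\otimes_{k[x]}k(x)=k(x)^{[2]}$. A \emph{frame} is a pair $z,t\in A$ with $A\subseteq k(x)[z,t]$. Frames exist, by clearing denominators. Given a frame, put $D=k[x,z,t]$, and let $J$ be the Jacobian determinant of $x,z,t$ with respect to fixed coordinates of $A$. For a prime $\pi$ of $k[x]$ put
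\[
\q_\pi:=\ker\big(D/\pi D\to A/\pi A\big)\subseteq (k[x]/\pi)[z,t].
\]
Since $A$ is finitely generated, $A[1/u]=D[1/u]$ for some non-zero $u\in k[x]$.

\begin{lem}\label{basic}
\begin{enumerate}[\rm(i)]
\item Each prime $\pi$ of $k[x]$ is prime in $A$. In particular $\q_\pi$ is a prime ideal.
\item $J$ is a non-zero element of $k[x]$.
\item $\q_\pi=0$ for almost all $\pi$. If $\q_\pi=0$, then $A\otimes_{k[x]}k[x]_{(\pi)}=k[x]_{(\pi)}[z,t]$.
\end{enumerate}
\end{lem}

\begin{proof}
If $b(x)/c(x)\in A$ with $b,c$ coprime, then $1/c\in A$ by B\'ezout's identity. So $A\cap k(x)=k[x]$. It follows that an element of $A$ which is a unit of $k(x)[z,t]$ lies in $k[x]$. This applies to the factors of $\pi$, which gives (i). It also applies to $J$, because $dx,dz,dt$ is a basis of $\Omega_{A[1/u]/k}$. For (iii), note that $\q_\pi=0$ if $\pi\nmid u$, and that $\q_\pi=0$ means $\pi A\cap D=\pi D$.
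\end{proof}

For the rest of the section we assume:
\begin{quote}
(H)\quad $k$ is algebraically closed and $\q_x=(f)$, where $f\in k[z,t]$ is irreducible and is not a coordinate.
\end{quote}
Put $S=\Spec A/xA$ and $\Gamma=\Spec k[z,t]/(f)$. The map $S\to\Gamma$ is dominant. Since $f\notin k[z]$, the function $z$ is non-constant on $S$. For $n\geqslant1$ let $I_n$ be the image of $x^nA\cap D$ in $D/xD=k[z,t]$. Then $I_1=(f)$ and $I_nI_{n'}\subseteq I_{n+n'}$. Our first aim is to determine these ideals up to integral closure.

\begin{lem}\label{count}
\begin{enumerate}[\rm(i)]
\item The normalization of $\Gamma$ is $\A^1$.
\item Let $z_0\in k$ and let $r$ be the number of minimal primes of the ring $(A/xA)\otimes_{k[z]}k[[z-z_0]]$. Then $r\geqslant1$, and the curve $\Phi=S\cap\{z=z_0\}$ has at least $r$ irreducible components.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a finite set $\Sigma\subset\A^1$ containing $0$ and the roots of $u$. In the exact sequence
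\[
H^3_c(\A^3)\to H^3_c(x^{-1}(\Sigma))\to H^4_c\big((\A^1\setminus\Sigma)\times\A^2\big)
\]
the outer terms vanish. Hence $H^3_c(S)=0$. By Lemma~\ref{curve} the normalization of $\Gamma$ has $H^1=0$, which proves (i).

Let $K'$ be the algebraic closure of $k(z)$ in $k(S)$, and let $\Gamma'$ be the normalization of the $z$-line in $K'$. By flatness, $r$ is the number of minimal primes of $k(S)\otimes_{k(z)}k((z-z_0))$. Since $K'$ is algebraically closed in $k(S)$, this is the number of points of $\Gamma'$ above $z_0$. Removing these points from the affine curve $\Gamma'$ leaves a curve with $\dim H^1\geqslant r$. So $\dim H^3_c(S\setminus\Phi)\geqslant r$ by Lemma~\ref{curve}. As $H^3_c(S)=0$, the map $H^2_c(\Phi)\to H^3_c(S\setminus\Phi)$ is onto, and (ii) follows.
\end{proof}

\begin{lem}\label{local}
Let $z_0\in k$ and $\Lambda=k[[z-z_0]][t]$. There are an integer $N\geqslant1$ and a monic polynomial $\overline Q\in I_N\Lambda$ of positive degree in $t$ such that $\overline Q^{\,n}$ divides $h^N$ for all $n\geqslant 1$ and all $h\in I_n\Lambda$.
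\end{lem}

\begin{proof}
We may take $z_0=0$. Put $C=k[[x,z]]$ and $A'=A\otimes_{k[x,z]}C$. The map $k[x,z]\to C$ is regular, so $A'$ is a regular ring, flat over $A$. It is a domain, with $A'[1/x]=C[1/x][t]$. The closed fibre of $\Spec A'\to\Spec C$ is the Cohen--Macaulay curve $\Phi=\Spec A/(x,z)$. By Lemma~\ref{count}, the number $q$ of its components is at least the number $r\geqslant 1$ of components of $\{x=0\}$ in $\Spec A'$. Let $\mu_L$ be the multiplicity in $\Phi$ of a component $L$.

\smallskip\noindent
{\it Step} 1: {\it transversal divisors.}
Call a prime divisor $\Delta$ of $\Spec A'$ \emph{transversal} if $\Delta\cap\Phi$ has an isolated point $P$. Since $C$ is henselian, the coordinate ring of $\Delta$ is then local and finite over $C$, so $\Delta\cap\Phi=\{P\}$. This ring is Cohen--Macaulay of dimension two, hence free over $C$. Its rank is the intersection number $\Delta\cdot\Phi$. The minimal polynomial $Q_\Delta\in C[t]$ of $t$ on $\Delta$ is therefore monic of degree $\Delta\cdot\Phi$. The divisor $\operatorname{div}Q_\Delta-\Delta$ is supported on $\{x=0\}$.

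Let $P\in L$ be a smooth point of $\Phi_{\rm red}$. Let $g$ be regular at $P$, with $g|_L\ne0$. All components $\Delta$ of $\operatorname{div}g$ through $P$ are transversal, and additivity of lengths gives
\begin{equation}\label{length}
\sum_{\Delta\ni P}\ord_\Delta(g)\deg Q_\Delta=\mu_L\ord_P(g|_L).
\end{equation}
For each $L$ choose such a point $P_L$, and a function which restricts to a local parameter of $L$ at $P_L$. Its divisor near $P_L$ is a transversal prime divisor $\Delta_L$. The corresponding polynomial $Q_L$ has degree $\mu_L$.

\smallskip\noindent
{\it Step} 2: {\it a function whose zero scheme is finite over $C$.}
Take the orders of $x$ and of the $Q_L$ along the components of $\{x=0\}$. These are $q+1>r$ vectors in $\bZ^r$, and the first is non-zero. So there are integers $N$ and $c_L$, with some $c_L\ne0$, such that
\[
y:=x^{-N}\prod_LQ_L^{c_L}\qquad\text{has divisor}\qquad\sum_Lc_L\Delta_L .
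\]
Write $y=x^{-N}Q_+/Q_-$, separating positive and negative exponents, and put $d_\pm=\deg Q_\pm$. We claim that $d_+=0$ or $d_-=0$.

The function $y|_L$ has order $c_L$ at $P_L$. So for general $\lambda\in k$ the function $y|_L-\lambda$ has at least $|c_L|$ zeros, counted with multiplicity, at smooth points of $\Phi_{\rm red}$ other than $P_L$. By \eqref{length}, the non-zero polynomial $x^{-N}Q_+-\lambda Q_-$ has degree at least $\sum|c_L|\mu_L=d_++d_-$ in $t$. Its degree is at most $\max(d_+,d_-)$, which proves the claim.

After inverting $y$ if necessary, we have $y=Q/x^N\in A'$, where $Q\in C[t]$ is monic of degree $d\geqslant1$. Here $N\geqslant0$, since $Q$ is regular along $\{x=0\}$. The ring $A'/yA'$ is finite over $C$. It is Cohen--Macaulay of dimension two at each maximal ideal, so it is free over $C$. As $y$ is a non-zero-divisor, $A'/y^lA'$ is free over $C[y]/(y^l)$ for every $l$.

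\smallskip\noindent
{\it Step} 3: {\it divisibility.}
By flatness, $I_n\Lambda$ is the image of $x^nA'\cap C[t]$ modulo $x$. In particular the image $\overline Q$ of $Q$ lies in $I_N\Lambda$, once we know that $N\geqslant1$. Let $H\in x^nA'\cap C[t]$ have image $h$. The ring $C[t]$ is free of rank $d$ over $C[Q]$. Write the Cayley--Hamilton identity for $H$ as
\[
H^d+B_1(Q)H^{d-1}+\dots+B_d(Q)=0,\qquad B_i(Q)\in C[Q].
\]
The characteristic polynomial of $H/x^n\in A'$ over $C[1/x][y]$ has coefficients $x^{-ni}B_i(x^Ny)$. Modulo $y^l$ it can be computed in a basis of $A'/y^lA'$ over $C[y]/(y^l)$. As $l$ is arbitrary, $x^{-ni}B_i(x^Ny)\in C[y]$. So the coefficient of $Q^s$ in $B_i$ is divisible by $x$ whenever $Ns<ni$.

Now reduce the identity modulo $x$. If $N=0$ we get $h=0$, which is false for $n=1$ and $H=f$. Thus $N\geqslant1$. For every prime $\varpi$ of the UFD $\Lambda$, the reduction of $B_i(Q)$ has order at least $(ni/N)\ord_\varpi\overline Q$. Hence $\ord_\varpi h\geqslant(n/N)\ord_\varpi\overline Q$.
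\end{proof}

\begin{prop}\label{global}
There are integers $m,n\geqslant1$ such that $f^m\in I_n$, and such that $f^{mn'}$ divides $h^n$ for all $n'\geqslant1$ and all $h\in I_{n'}$.
\end{prop}

\begin{proof}
Fix $z_0$ and use the notation of Lemma~\ref{local}. The lemma gives $I_{Nl}\Lambda=\overline Q^{\,l}\Lambda$ for all $l\geqslant1$. Write $I_N=f^{e}\mathfrak b$ with $\mathfrak b\not\subseteq(f)$. Since $f^N\in I_N$, the zero set $V(\mathfrak b)$ is finite. The ideal $\mathfrak b\Lambda$ is principal and, by flatness, lies in no prime of height one. So $\mathfrak b\Lambda=\Lambda$ and $\overline Q\Lambda=f^e\Lambda$. In particular $f$ has a prime factor in $\Lambda$, and this factor contracts to $(f)$ by flatness. Comparing orders along it gives
\[
\ord_fh\geqslant n'e/N\qquad(h\in I_{n'}),
\]
with equality for $n'=N$ and some $h$. Therefore $\rho:=e/N$ does not depend on $z_0$. Moreover $I_{Nl}$ agrees with $(f^{\rho Nl})$ along the line $z=z_0$, and also outside $V(\mathfrak b)$.

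Finitely many lines $z=z_i$ cover $V(\mathfrak b)$. Let $n$ be a common multiple of $N$ and of the integers that Lemma~\ref{local} attaches to these $z_i$. Then $I_n=(f^{\rho n})$, and we take $m=\rho n$.
\end{proof}

\begin{prop}\label{simple}
Let $R=k[x]_{(x)}$. Then $A\otimes_{k[x]}R=R[z,t,f/x]$.
\end{prop}

\begin{proof}
A non-zero $g\in k(x)[z,t]$ can be written as $x^{-s}(h+xg')$, with $0\ne h\in k[z,t]$ and $g'\in R[z,t]$. Put $\delta(g)=s$ and $\hat g=hx^{-s}$. The graded ring of $A$ for the degree function $\delta$ is
\[
\gr A=k[x,z,t]\oplus\bigoplus_{s\geqslant1}I_sx^{-s}\subseteq k[x^{\pm1},z,t].
\]
Take $m,n$ from Proposition~\ref{global}. Since $f\in I_1$, we have $m\leqslant n$. If $m=n$, then $I_s=(f^s)$ for all $s$, and the assertion follows by induction on $\delta(g)$. We assume that $m<n$ and derive a contradiction.

\smallskip\noindent
{\it Step} 1: {\it an exponential map on $\gr A$.}
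Write $A=k[u_1,u_2,u_3]$. As $\delta(f/x)=1$, we may assume that $\delta(u_1)>0$. Let $\phi$ fix $u_1,u_2$ and send $u_3$ to $u_3+U$. Put
\[
\gamma=\max\Big\{\frac{\delta(\phi_i(g))-\delta(g)}{i}\ :\ g\in\{x,z,t\},\ i\geqslant1,\ \phi_i(g)\ne0\Big\}.
\]
Extend $\delta$ to $A[U]$ by $\delta(\sum g_iU^i)=\max(\delta(g_i)-i\gamma)$. The graded ring is then $(\gr A)[U]$. For $g\in\{x,z,t\}$ we have $\delta(\phi(g))=\delta(g)$, and the leading form of $\phi(g)$ is congruent to $g$ modulo $U$. These three leading forms are therefore algebraically independent. Hence $\delta\circ\phi=\delta$ on $D$, and so on $A$.

Consequently $\phi$ induces a homomorphism $\hat\phi:\gr A\to(\gr A)[U]$. The identities defining an exponential map pass to leading forms, so $\hat\phi$ is an exponential map. It is non-trivial by the choice of $\gamma$, and it fixes $\hat u_1$. By Proposition~\ref{global}, $\hat u_1^{\,n}$ is divisible in $\gr A$ by $y_0:=f^m/x^n$. So $\hat\phi$ fixes $y_0$, by Lemma~\ref{exp}(i).

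\smallskip\noindent
{\it Step} 2: {\it normalization.}
Write $n/m=j/i$ in lowest terms, so that $j\geqslant2$. Choose integers $\alpha,\beta$ with $\alpha j+\beta i=1$. Put $y=f^i/x^j$ and $\xi=f^\alpha x^\beta$. Then $y_0$ is a power of $y$, $x=\xi^iy^{-\alpha}$ and $f=\xi^jy^\beta$. Consider
\[
B=k[y^{\pm1},\xi,z,t]\cong k[Y^{\pm1},X,Z,T]/(X^jY^\beta-f(Z,T)).
\]
Since $\gcd(j,\beta)=1$, a singular point of this hypersurface has $X=0$ and lies over a singular point of $\Gamma$. So the singular locus has codimension at least two, and $B$ is normal. By Proposition~\ref{global}, each element of $I_sx^{-s}$ has its $n$-th power in $k[z,t,y_0]$. Thus $B$ contains $(\gr A)[1/y_0]$. It is integral and birational over this ring. By Lemma~\ref{exp}(iii), $\hat\phi$ extends to $B$, and the extension fixes the unit $y$.

\smallskip\noindent
{\it Step} 3: {\it the contradiction.}
Make the free base change $y=y_1^i$. Since $f=(\xi y_1^{-\alpha})^jy_1$, the resulting ring is $B_1[1/Y]$, where
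\[
B_1=k[X,Y,Z,T]/(X^jY-f(Z,T)).
\]
It carries a non-trivial exponential map fixing $Y$. After replacing $U$ by $Y^lU$ with $l$ large, this map preserves $B_1$. So $Y\in\dk(B_1)$. The maps given by $Z\mapsto Z+X^jU$ and by $T\mapsto T+X^jU$ show that $X,Z,T\in\dk(B_1)$ as well.

By Proposition~\ref{gupta}, $f=a_0(z_1)+a_1(z_1)t_1$ in suitable coordinates. If $z_1$ is constant on $\Gamma$, then $f$ is a coordinate. Otherwise $a_1\neq0$, and $a_0,a_1$ are coprime. Then $a_1(z_1)$ is a unit on $\Gamma$, so it is constant by Lemma~\ref{count}(i). Hence $a_1\in k^*$, and again $f$ is a coordinate. This contradicts (H).
\end{proof}

\section{Simple roots and loop spaces}\label{loops}

In this section $k$ is algebraically closed of characteristic $p>0$, and $\cO=k[[\tau]]$. On $k((\tau))$ we write $\ord$ for the order and $\res$ for the coefficient of $\tau^{-1}$. A \emph{box} is a subset $V=\tau^{n_1}\cO\times\dots\times\tau^{n_d}\cO$ of $k((\tau))^d$. For large $r$, the quotient $V/\tau^r\cO^d$ is an affine space over $k$ whose coordinates are Laurent coefficients. If $g$ is a polynomial and $n$ is fixed, then for large $r$ the coefficients of $g(v)$ in degrees less than $n$ are regular functions on this space.

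In each argument the integer $r$ is chosen last. It is so large that all the conditions and functions involved depend only on classes modulo $\tau^r$. When speaking of varieties we use the same symbol for a box and for its truncation. For $G\in k[X,Y,Z,T]$ and a box $V\subset k((\tau))^4$, we define the reduced variety
\[
\cZ_n(V)=\{v\in V/\tau^r\cO^4\ :\ G(v)\in\tau^n\cO\}.
\]
If $V\subseteq V'$, then $\cZ_n(V)$ is closed in $\cZ_n(V')$.

The first lemma rests on a computation familiar from the change of variables formula of motivic integration (\cite{DL}).

\begin{lem}\label{vanish}
Suppose that $k[X,Y,Z,T]/(G)=k^{[3]}$. Every box $V$ lies in a box $V_1$ such that the restriction $H^*_c(\cZ_n(V_1))\to H^*_c(\cZ_n(V))$ is zero for all large $n$ and all $r\gg n$.
\end{lem}

\begin{proof}
Choose polynomial maps $u:\A^4\to\A^3$ and $P:\A^3\to\A^4$ with
\[
G\circ P=0,\qquad u\circ P=\mathrm{id},\qquad P\circ u\equiv\mathrm{id}\pmod G .
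\]
Let $\Theta(w)$ be the Jacobian matrix of $(u,G)$ at $P(w)$. It is invertible for every $w\in\A^3$, so $\det\Theta\in k^*$. Choose boxes $W_1\subsetneq W_2$ in $k((\tau))^3$ with $u(V)\subseteq W_1$. Choose a box $V_1$ containing $V$, $\cO^4$ and $P(W_2)$. For $i=1,2$ put
\[
\cZ^i=\{v\in\cZ_n(V_1):u(v)\in W_i\}.
\]
Then $\cZ_n(V)\subseteq\cZ^1\subseteq\cZ^2\subseteq\cZ_n(V_1)$ are closed embeddings. We show that $u$ makes $\cZ^i$ a vector bundle of rank $4(r-n)$ over $W_i/\tau^n\cO^3$.

Consider the entries of $u$, $G$, $P$, $\Theta^{\pm1}$ and $(\mathrm{id}-P\circ u)/G$, together with all their Taylor coefficients. Choose $c\geqslant0$ such that these take values in $\tau^{-c}\cO$ on $V_1$ or $W_2$, as appropriate. Let $n\geqslant3c$ and $r\geqslant n+c$. Represent a point of $W_i/\tau^n\cO^3$ by a triple $w$ of Laurent polynomials of degree less than $n$. A point $v\in\cZ^i$ above $w$ satisfies
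\[
v-P(w)=\big(v-P(u(v))\big)+\big(P(u(v))-P(w)\big)\in\tau^{n-c}\cO^4 .
\]
For any $\epsilon\in\tau^{n-c}\cO^4$ we have $P(w)+\epsilon\in V_1$, and Taylor's formula gives
\[
(u,G)(P(w)+\epsilon)\equiv(w,0)+\Theta(w)\epsilon\pmod{\tau^n}.
\]
So $v\mapsto(w,v-P(w))$ identifies $\cZ^i$ with the family of kernels of the linear maps
\[
\Theta(w):\tau^{n-c}\cO^4/\tau^r\cO^4\longrightarrow\tau^{n-2c}\cO^4/\tau^n\cO^4 .
\]
The kernel at $w$ is $\Theta(w)^{-1}\tau^n\cO^4/\tau^r\cO^4$. Its dimension is $4(r-n)$, because $\det\Theta\in k^*$. This proves the claim.

By (C2), $H^*_c(\cZ^1)$ and $H_c^*(\cZ^2)$ are concentrated in two different degrees. So the restriction from the second to the first is zero.
\end{proof}

\begin{lem}\label{tube}
Let $\alpha,\beta\geqslant2$ be coprime, and give $Z,T$ the weights $\alpha,\beta$. Suppose that the form of highest weight of $f\in k[Z,T]$ is a non-zero multiple of $(Z^\beta-cT^\alpha)^e$, where $c\in k^*$ and $e\geqslant1$. Let $\Pi\supseteq\cO^2$ be a box. Then, for large $r$, $\cO^2/\tau^r\cO^2$ is an irreducible component of
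\[
\{(z,t)\in\Pi/\tau^r\cO^2\ :\ f(z,t)\in\tau^{-1}\cO\}.
\]
\end{lem}

\begin{proof}
It suffices to show that this set has dimension at most $2r$. By symmetry assume that $p\nmid\alpha$. Let $(z,t)\notin\cO^2$ be a point of the set, and put $\nu=\max(-\ord z/\alpha,-\ord t/\beta)$. Then $\alpha\beta e\nu\geqslant2$. So $f(z,t)$ and all its terms of lower weight have order greater than $-\alpha\beta e\nu$. Hence the leading terms of $z^\beta$ and $ct^\alpha$ cancel. This gives $\ord z=-\alpha\nu$ and $\ord t=-\beta\nu$, so $\nu$ is a positive integer.

Fix $\nu$ and a representative $z$. The polynomial $\tau^{\alpha\beta e\nu}f(z,\tau^{-\beta\nu}T)\in\cO[T]$ has degree $\alpha e$ and its leading coefficient is a unit. Its reduction has $\alpha$ distinct roots, each of multiplicity $e$. Let $\theta_1,\dots,\theta_{\alpha e}$ be its roots in an algebraic closure of $k((\tau))$, and put $t'=\tau^{\beta\nu}t$. Then
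\[
\sum_i\ord(t'-\theta_i)\geqslant\alpha\beta e\nu-1,
\]
and at most $e$ of the terms are non-zero. Therefore $\ord(t'-\theta_i)\geqslant\alpha\beta\nu-1$ for some $i$. So $t$ lies in one of finitely many cosets of $\tau^{\alpha\beta\nu-\beta\nu-1}\cO$. The locus with this value of $\nu$ thus has dimension at most
\[
(r+\alpha\nu)+(r-\alpha\beta\nu+\beta\nu+1)=2r+1-\nu(\alpha\beta-\alpha-\beta)\leqslant2r .
\]
Only finitely many values of $\nu$ occur.
\end{proof}

\begin{lem}\label{nonvanish}
Let $G=a(X)Y-F(X,Z,T)$ with $a(0)=0\ne a'(0)$. Suppose that $f=F(0,Z,T)$ is as in Lemma~\ref{tube}. Put
\[
V=\tau\cO\times\tau^{-2}\cO\times\cO^2 .
\]
Then every box lies in a box $V'\supseteq V$ such that $H^*_c(\cZ_n(V'))\to H^*_c(\cZ_n(V))$ is non-zero for all $n\geqslant1$ and all $r\gg n$.
\end{lem}

\begin{proof}
Take $M\geqslant0$ large and put $\Pi=(\tau^{-M}\cO)^2$. Then take $N\geqslant2$ large. We can arrange that the given box lies in
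\[
V'=\tau^{-M}\cO\times\tau^{-N}\cO\times\Pi ,
\]
and that
\begin{equation}\label{Ff}
F(x,z,t)-f(z,t)\in\cO\qquad\text{for }x\in\tau^N\cO,\ (z,t)\in\Pi .
\end{equation}
We also use the intermediate box $V''=\tau\cO\times\tau^{-N}\cO\times\cO^2$.

Choose $m\geqslant2$ such that $a(X)Y$ and $F$ map $V'$ into $\tau^{-m}\cO$. Put $E=\tau^{-n}\cO/\tau^m\cO$. The residue pairs $E$ perfectly with $\tau^{-m}\cO/\tau^n\cO$. On $E\times V'$ consider the function $\varphi(\eta,v)=\res(\eta G(v))$. Write $\cH(W)=H^*_c(W,\varphi)$ for a locally closed subset $W$. Integrating over $\eta$ identifies the map in the statement, up to a shift, with $\cH(E\times V')\to\cH(E\times V)$.

Let $E^+=\tau\cO/\tau^m\cO$, let $E^-$ be its open complement in $E$, and let $E^0=\{\ord\eta=0\}$. The set $E^0$ is closed in $E^-$. By (C1) there is a commutative diagram
\[
\begin{array}{ccccc}
\cH(E\times V')&\longleftarrow&\cH(E^-\times V')&\stackrel{\rho_1}{\longrightarrow}&\cH(E^0\times V'')\\[2pt]
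\big\downarrow&&\big\downarrow&&\big\downarrow{\scriptstyle\rho_2}\\[2pt]
\cH(E\times V)&\stackrel{\iota}{\longleftarrow}&\cH(E^-\times V)&\longrightarrow&\cH(E^0\times V).
\end{array}
\]
The arrows pointing left are extensions by zero, and the others are restrictions. We show that $\rho_1\ne0$, that $\rho_2$ is bijective, and that $\iota$ is injective. The left vertical arrow is then non-zero, as required.

\smallskip\noindent
{\it Step} 1: $\rho_1\ne0$.
Integrating over $y$ replaces $E^-\times V'$ by
\[
W'=\{(\eta,x,z,t)\in E^-\times\tau^{-M}\cO\times\Pi\ :\ \eta\,a(x)\in\tau^N\cO\},
\]
with the function $\varphi'=-\res(\eta F(x,z,t))$. It replaces $E^0\times V''$ by the irreducible closed subset $W''=E^0\times\tau^N\cO\times\cO^2$, on which $\varphi'=0$.

On $W'$ we have $\ord a(x)\geqslant N$. So $x\in\cO$, and the constant term of $x$ is a root of $a$. The part of $W'$ where this root is $0$ is open and closed, and there $\ord a(x)=\ord x$. On that part, $\ord x\leqslant N$ forces $\ord x=N$ and $\ord\eta=0$. Hence $E^0\times\{\ord x=N\}\times\Pi$ is open in $W'$.

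By Lemma~\ref{tube} there is an open set $\Pi_0\subseteq\Pi$ which meets $\cO^2$ and satisfies $f(z,t)\notin\tau^{-1}\cO$ on $\Pi_0\setminus\cO^2$. Put
\[
\Omega=E^0\times\{\ord x=N\}\times\Pi_0 .
\]
This set is open in $W'$, and on it $\varphi'=-\res(\eta f(z,t))$ by \eqref{Ff}. Now $E^0=\mathbb G_m\times E^+$, and integrating over $E^+$ imposes the condition $f(z,t)\in\tau^{-1}\cO$. Thus $H^*_c(\Omega\setminus W'',\varphi')=0$. So the restriction $H^*_c(\Omega,\varphi')\to H^*_c(\Omega\cap W'')$ is bijective. The map $H^*_c(\Omega\cap W'')\to H_c^*(W'')$ is non-zero by (C2). By (C1) their composite factors through $\rho_1$.

\smallskip\noindent
{\it Step} 2: {\it $\rho_2$ is bijective.}
On $E^0\times V''$ we have $\varphi=\res(\eta\,a(x)y)$. The complement of $E^0\times V$ is the union of the strata $\ord y=-i$, for $3\leqslant i\leqslant N$. On such a stratum write $x=x'+\xi\tau^{i-1}$, where $\xi$ is the coefficient of $\tau^{i-1}$ in $x$. Since $x,x'\in\tau\cO$,
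\[
a(x)\equiv a(x')+a'(0)\,\xi\,\tau^{i-1}\pmod{\tau^i}.
\]
So $\varphi$ is the sum of a function independent of $\xi$ and of $a'(0)\eta_0y_{-i}\,\xi$. Here $\eta_0$ and $y_{-i}$ are the leading coefficients of $\eta$ and $y$. The coefficient of $\xi$ vanishes nowhere. By (C3) each stratum has $\cH=0$, and (C1) gives the assertion.

\smallskip\noindent
{\it Step} 3: {\it $\iota$ is injective.}
By (C1) it suffices to show that $\cH(E\times V)\to\cH(E^+\times V)$ is onto. Integrating over $y$ replaces $E\times V$ by
\[
W=\{(\eta,x,z,t)\in E\times\tau\cO\times\cO^2\ :\ \eta x\in\tau^2\cO\}.
\]
It replaces $E^+\times V$ by the affine space $W^+=E^+\times\tau\cO\times\cO^2$, on which the function $-\res(\eta F)$ is zero. The non-empty open subset $\{\ord x=1\}$ of $W$ is contained in $W^+$. By (C2), its top class extends by zero to a class on $W$ whose restriction generates $H^*_c(W^+)$.
\end{proof}

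\begin{thm}\label{root}
Let $G=a(X)Y-F(X,Z,T)$, where $0$ is a simple root of $a$. Suppose that $f=F(0,Z,T)$ is irreducible and that the curve $f=0$ has normalization $\A^1$. If $k[X,Y,Z,T]/(G)=k^{[3]}$, then $f$ is a coordinate of $k[Z,T]$.
\end{thm}

\begin{proof}
Suppose not. Let $(z(\theta),t(\theta))$ be a birational polynomial parametrization of the curve. Change coordinates in $k[Z,T]$ so that $\deg z+\deg t$ is least. Neither polynomial is constant, since $f$ is not a coordinate. Neither degree divides the other, since an elementary map would then lower the sum. So $\deg z=\alpha e$ and $\deg t=\beta e$, with $\alpha,\beta\geqslant2$ coprime.

Up to a scalar, $f$ is the resultant of $z(\theta)-Z$ and $t(\theta)-T$ with respect to $\theta$. Its form of highest weight is obtained by keeping only the leading terms of $z(\theta)$ and $t(\theta)$. It is therefore a non-zero multiple of $(Z^\beta-cT^\alpha)^e$ with $c\in k^*$.

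Let $V$ be the box in Lemma~\ref{nonvanish}, and let $V_1$ be given by Lemma~\ref{vanish}. Let $V'\supseteq V_1$ be given by Lemma~\ref{nonvanish}. For large $n$ and $r\gg n$, the non-zero map $H^*_c(\cZ_n(V'))\to H^*_c(\cZ_n(V))$ factors through the zero map $H^*_c(\cZ_n(V_1))\to H^*_c(\cZ_n(V))$. This is a contradiction.
\end{proof}

\section{Main Theorems}\label{main}

We prove Theorem~B in a stronger form, which gives information about every frame. Frames and the ideals $\q_\pi$ were defined at the start of Section~\ref{prop}.

\begin{thm}\label{thmB}
Let $k$ be any field and $A=k^{[3]}$. Let $x\in A\setminus k$ satisfy $A\otimes_{k[x]}k(x)=k(x)^{[2]}$. Then:
\begin{enumerate}[\rm(i)]
\item For every frame $z,t$ and every prime $\pi$ of $k[x]$, the ideal $\q_\pi$ is zero or contains a coordinate of $(k[x]/\pi)[z,t]$.
\item $A=k[x]^{[2]}$.
\end{enumerate}
\end{thm}

\begin{proof}
{\it Step} 1: {\it over any field, {\rm(i)} implies {\rm(ii)}.}
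Choose a frame for which $\deg_xJ$ is least. Suppose that $\q_\pi\ne0$ for some $\pi$. By (i) and Lemma~\ref{jvdk}(i), $D=k[x,z_1,t_1]$ with $z_1\in\pi A$. Then $z_1/\pi,t_1$ is a frame whose Jacobian is a constant multiple of $J/\pi$, a contradiction. So all $\q_\pi$ vanish, and $A=k[x,z,t]$ by Lemma~\ref{basic}(iii).

\smallskip\noindent
{\it Step} 2: {\it {\rm(i)} holds if $k$ is algebraically closed.}
Suppose not. After translating $x$, there is a frame for which $\q_x$ is non-zero and contains no coordinate. Among such frames choose one with $\deg_xJ$ least.

Suppose that $\q_{x-\lambda}$ contains a coordinate $z_1$ for some $\lambda\ne0$, and write $k[z,t]=k[z_1,t_1]$. The frame $z_1/(x-\lambda),t_1$ has a Jacobian of smaller degree. It gives the same ring $D/xD$ and the same ideal $\q_x$. This contradicts minimality. So no $\q_{x-\lambda}$ contains a coordinate. In particular, none of these prime ideals is maximal.

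Let $\Sigma$ be the finite set of $\lambda$ with $\q_{x-\lambda}\ne0$; it contains $0$. For $\lambda\in\Sigma$ we have $\q_{x-\lambda}=(f_\lambda)$, where $f_\lambda$ is irreducible and not a coordinate. Thus (H) holds with $x-\lambda$ in place of $x$. Put $a=\prod_{\lambda\in\Sigma}(x-\lambda)$, and choose $F\in D$ with $F(\lambda,z,t)=f_\lambda$ for all $\lambda\in\Sigma$. By Proposition~\ref{simple} and Lemma~\ref{basic}(iii), the rings $A$ and $D[F/a]$ have the same localization at every maximal ideal of $k[x]$. Hence
\[
A=D[F/a]\cong k[X,Y,Z,T]/(a(X)Y-F(X,Z,T)).
\]
By Lemma~\ref{count}(i), the curve $f_0=0$ has normalization $\A^1$.

In positive characteristic, Theorem~\ref{root} now says that $f_0$ is a coordinate, a contradiction. In characteristic zero, a singular point $(z_0,t_0)$ of the curve would give the singular point $(0,F_X(0,z_0,t_0)/a'(0),z_0,t_0)$ of $\Spec A$. So the curve is $\A^1$, and Theorem~\ref{classical}(i) gives the same contradiction.

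\smallskip\noindent
{\it Step} 3: {\it {\rm(i)} holds over any field.}
Let $\lambda\in\kb$ be a root of $\pi$, put $\kappa=k(\lambda)$, and let $L$ be the separable closure of $\kappa$ in $\kb$. Put
\[
A_L=A\otimes_kL,\qquad B=A_L/(x-\lambda)=(A/\pi A)\otimes_\kappa L .
\]
By Steps 1 and 2, $B\otimes_L\kb=\kb^{[2]}$. In particular $B$ is a regular domain.

We claim that $\Pic B=0$; the argument is that of \cite[Theorem~4.1]{GGP}. Choose a square-free $u\in L[x]$, divisible by $x-\lambda$, with $A_L[1/u]=L[x,1/u]^{[2]}$. By homotopy invariance, the flat map $L[x]\to A_L$ induces isomorphisms on all the groups $G_i$, and so does its localization at $u$. The five lemma, applied to the localization sequences, shows that $G_0(L[x]/u)\to G_0(A_L/uA_L)$ is bijective. Taking the direct factor at $\lambda$ gives $K_0(B)=G_0(B)=\bZ$. This proves the claim.

Now let $\q_\pi\ne0$. By flatness, $\q_\pi\otimes_\kappa\kb$ is the corresponding ideal over $\kb$. So it is prime, and it contains a coordinate by Step~2. If $\q_\pi$ is maximal, its residue field must be $\kappa$. Then it contains $z-c$ for some $c\in\kappa$.

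Otherwise $\q_\pi=(f)$, where $f$ is a coordinate of $\kb[z,t]$. Put $B_0=L[z,t]/(f)\subseteq B$. This is the ring of a smooth curve over a separably closed field, so it has a maximal ideal $\mathfrak m$ with residue field $L$. Write $B_0\otimes_L\kb=\kb[\theta]$, where $\theta$ generates $\mathfrak m\otimes_L\kb$. The ideal $\mathfrak mB$ is invertible, hence equal to $bB$ for some $b$. The elements $b$ and $\theta$ generate the same ideal of $\kb^{[2]}$, so $b\in\kb^{\,*}\theta$. Therefore $b\in B\cap(B_0\otimes_L\kb)=B_0$. By faithful flatness $B_0=L[b]$. Lemma~\ref{jvdk}(ii) now shows that $f$ is a coordinate of $\kappa[z,t]$.
\end{proof}

\begin{thm}\label{thmA}
Let $k$ be any field and let $G$ and $A$ be as in \eqref{AI}. Then statements {\rm(i)--(v)} of Theorem~A are equivalent.
\end{thm}

\begin{proof}
The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iv) and (i)$\Rightarrow$(iii)$\Rightarrow$(iv) are clear.

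(iv)$\Rightarrow$(v): The images of $Z$ and $T$ form a frame for $x$. Let $\pi$ be the minimal polynomial of a root $\lambda$ of $a$. Since $A$ is a domain, $F(\lambda,Z,T)\ne0$. By Lemma~\ref{basic}(i), the ring
\[
A/\pi A=k(\lambda)[Y,Z,T]/(F(\lambda,Z,T))
\]
is a domain. So $F(\lambda,Z,T)$ is irreducible, and it generates $\q_\pi$. By Theorem~\ref{thmB}(i) it divides a coordinate. Hence it is a coordinate.

(v)$\Rightarrow$(i): This is contained in \cite[Lemmas~4.4 and~4.5]{GGP}; we give a short proof. By Lemma~\ref{jvdk}(i), $k[X,Z,T]=k[X,Z_1,T_1]$ with $Z_1\equiv F$ modulo each prime factor $\pi$ of $a$. Put $R=k[X,G,T_1]$ and $B=k[X,Y,Z,T]$. Then $B[1/a]=R[1/a][Z_1]$. Since $G\equiv-Z_1\pmod\pi$, the ring $R/\pi R$ embeds in $B/\pi B$, and $B/\pi B=(R/\pi R)[Y]$. By Theorem~\ref{classical}(iii), $B=R^{[1]}$.
\end{proof}

Recall that an \emph{$\A^2$-fibration} over a ring $R$ is a finitely generated flat $R$-algebra whose fibre at each prime ideal is a polynomial ring in two variables over the residue field.

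\begin{cor}\label{zcp}
Let $B$ be an $\A^2$-fibration over $k[x]$ with $B\ne k[x]^{[2]}$. Then $B^{[l]}=k^{[l+3]}$ for some $l\geqslant1$, but $B\ne k^{[3]}$.
\end{cor}

\begin{proof}
Asanuma proved that an affine fibration over a regular ring is stably isomorphic to the symmetric algebra of a projective module (\cite[Corollary~3.5]{As}). Over $k[x]$ this module is free, which gives the first assertion. The second follows from Theorem~\ref{thmB}.
\end{proof}

In characteristic zero the next statement is Maubach's theorem on commuting derivations (\cite{Mau}).

\begin{cor}\label{comm}
Let $\phi,\psi$ be commuting non-trivial exponential maps on $A=k^{[3]}$ with $A^\phi\ne A^\psi$. Then $A^\phi\cap A^\psi=k[x]$ for a coordinate $x$ of $A$.
\end{cor}

\begin{proof}
The rings $A^\phi$ and $A^\psi$ are algebraically closed in $A$ and have transcendence degree two. So $\psi$ restricts to a non-trivial exponential map on $A^\phi$. Its ring of invariants is factorially closed in $A$ and has transcendence degree one. By Theorem~\ref{classical}(ii) this ring is $k[x]$ for some $x$. By Lemma~\ref{exp}(ii), $A^\phi\otimes_{k[x]}k(x)=k(x)^{[1]}$.

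Let $\phi(s)$ have the least positive degree $d$, with leading coefficient $b$. Put $j=\deg\psi(b)$ and $s'=\psi_j(s)$. Since the maps commute, $\phi(s')$ has degree $d$ and leading coefficient $\psi_j(b)\in k[x]$. Lemma~\ref{exp}(ii) now gives $A\otimes_{k[x]}k(x)=k(x)^{[2]}$, and Theorem~\ref{thmB} applies.
\end{proof}

\begin{cor}\label{stable}
Let $A=k^{[3]}$ and $x\in A$. If $x$ is a coordinate of $A[U]$, then it is a coordinate of $A$.
\end{cor}

\begin{proof}
We have $(A\otimes_{k[x]}k(x))[U]=k(x)^{[3]}$. Bhatwadekar and Gupta proved that $B^{[1]}=K^{[3]}$ implies $B=K^{[2]}$ over any field $K$ (\cite{BG}). So Theorem~\ref{thmB} applies.
\end{proof}

A counterexample to the analogue of Corollary~\ref{stable} for $\bC^{[4]}$ is given in the preprint \cite{OAI}.

We end with two examples. In both, $k$ is algebraically closed of characteristic $p>0$, and
\[
f=Z^{p^e}+T+T^{sp},\qquad e,s\geqslant1,\quad p^e\nmid sp,\quad sp\nmid p^e,
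\]
is the Segre--Nagata line. Thus $k[Z,T]/(f)=k^{[1]}$, but $f$ is not a coordinate.

\begin{ex}\label{mlex}
Let $A=k[X,Y,Z,T]/(XY-f)$. It is an $\A^2$-fibration over $k[x]$, and $A^{[1]}=k^{[4]}$ (\cite[Propositions~2.15 and~3.6]{GGP}). Translating $t$ by $xU$, and translating $z$ by $yU$, gives exponential maps with rings of invariants $k[x,z]$ and $k[y,t]$. So $\ml(A)=k$ and $\dk(A)=A$. Nevertheless $A\ne k^{[3]}$, by Theorem~\ref{thmA}. Hence the further conditions of \cite[Theorem~4.6]{GGP}, which involve $\ml$ and $\dk$, cannot be added to Theorem~A.
\end{ex}

\begin{ex}\label{sharp}
(a) For $\lambda\in k$ we have $f-\lambda=f(Z-\lambda^{1/p^e},T)$. So every closed fibre of $f\in k[Z,T,U]$ is an affine plane. But $f$ is not a coordinate of $k[Z,T,U]$. If it were, Theorem~\ref{classical}(ii) would give $k[Z,T]=k[f]^{[1]}$. Thus the hypothesis of Theorem~B has to be made on the generic fibre.

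(b) With $A$ as in Example~\ref{mlex}, the ring $A[U]=k^{[4]}$ is an $\A^2$-fibration over $k[x,U]$. It is not trivial, as one sees by setting $U=0$. So Theorem~B does not extend to plane fibrations of $\A^4$.
\end{ex}

\begin{thebibliography}{99}
\small

\bibitem{AEH} S. S. Abhyankar, P. Eakin and W. Heinzer, {\it On the uniqueness of the coefficient ring in a polynomial ring}, J. Algebra 23 (1972), 310--342.

\bibitem{AM} S. S. Abhyankar and T. T. Moh, {\it Embeddings of the line in the plane}, J. Reine Angew. Math. 276 (1975), 148--166.

\bibitem{As} T. Asanuma, {\it Polynomial fibre rings of algebras over Noetherian rings}, Invent. Math. 87 (1987), 101--127.

\bibitem{BD} S. M. Bhatwadekar and A. K. Dutta, {\it Linear planes over a discrete valuation ring}, J. Algebra 166 (1994), 393--405.

\bibitem{BG} S. M. Bhatwadekar and N. Gupta, {\it A note on the cancellation property of $k[X,Y]$}, J. Algebra Appl. 14 (2015), 1540007.

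\bibitem{Bu} N. Budur, {\it Loops and mirrors}, arXiv:2611.14110.

\bibitem{BBLN} N. Budur, J. Fern\'andez de Bobadilla, Q. T. L\^e and H. D. Nguyen, {\it Cohomology of contact loci}, J. Differential Geom. 120 (2022), 389--409.

\bibitem{Cr} A. J. Crachiola, {\it The hypersurface $x+x^2y+z^2+t^3=0$ over a field of arbitrary characteristic}, Proc. Amer. Math. Soc. 134 (2006), 1289--1298.

\bibitem{DK} D. Daigle and S. Kaliman, {\it A note on locally nilpotent derivations and variables of $k[X,Y,Z]$}, Canad. Math. Bull. 52 (2009), 535--543.

\bibitem{De} P. Deligne, {\it Cohomologie \'etale} (SGA $4\frac12$), Lecture Notes in Math. 569, Springer, 1977.

\bibitem{DL} J. Denef and F. Loeser, {\it Germs of arcs on singular algebraic varieties and motivic integration}, Invent. Math. 135 (1999), 201--232.

\bibitem{DHM} H. Derksen, O. Hadas and L. Makar-Limanov, {\it Newton polytopes of invariants of additive group actions}, J. Pure Appl. Algebra 156 (2001), 187--197.

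\bibitem{EEO} M. El Kahoui, N. Essamaoui and M. Ouali, {\it Interpolation in the automorphism group of a polynomial ring}, Algebra Colloq. 27 (2020), 587--598.

\bibitem{GGP} P. Ghosh, N. Gupta and A. Pal, {\it On the family of affine threefolds $a(x)y=F(x,z,t)$}, arXiv:2403.17397.

\bibitem{GGP2} P. Ghosh, N. Gupta and A. Pal, {\it On embedding of linear hypersurfaces}, arXiv:2405.07205.

\bibitem{G1} N. Gupta, {\it On the cancellation problem for the affine space $\A^3$ in characteristic $p$}, Invent. Math. 195 (2014), 279--288.

\bibitem{G2} N. Gupta, {\it On the family of affine threefolds $x^my=F(x,z,t)$}, Compositio Math. 150 (2014), 979--998.

\bibitem{Ka} S. Kaliman, {\it Polynomials with general $\bC^2$-fibers are variables}, Pacific J. Math. 203 (2002), 161--190.

\bibitem{KVZ} S. Kaliman, S. V\'en\'ereau and M. Zaidenberg, {\it Simple birational extensions of the polynomial algebra $\bC^{[3]}$}, Trans. Amer. Math. Soc. 356 (2004), 509--555.

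\bibitem{vdK} W. van der Kulk, {\it On polynomial rings in two variables}, Nieuw Arch. Wisk. (3) 1 (1953), 33--41.

\bibitem{ML} L. Makar-Limanov, {\it On the hypersurface $x+x^2y+z^2+t^3=0$ in $\bC^4$ or a $\bC^3$-like threefold which is not $\bC^3$}, Israel J. Math. 96 (1996), 419--429.

\bibitem{Mau} S. Maubach, {\it The commuting derivations conjecture}, J. Pure Appl. Algebra 179 (2003), 159--168.

\bibitem{OAI} OpenAI, {\it A stable coordinate that is not a coordinate in four variables}, preprint (2026), github.com/openai/math.

\bibitem{RS} P. Russell and A. Sathaye, {\it On finding and cancelling variables in $k[X,Y,Z]$}, J. Algebra 57 (1979), 151--166.

\bibitem{Sa} A. Sathaye, {\it Polynomial ring in two variables over a D.V.R.: a criterion}, Invent. Math. 74 (1983), 159--168.

\bibitem{SS} P. Seidel and I. Smith, {\it The symplectic topology of Ramanujam's surface}, Comment. Math. Helv. 80 (2005), 859--881.

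\bibitem{Suz} M. Suzuki, {\it Propri\'et\'es topologiques des polyn\^omes de deux variables complexes, et automorphismes alg\'ebriques de l'espace $\bC^2$}, J. Math. Soc. Japan 26 (1974), 241--257.

\end{thebibliography}

\end{document}
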